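\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=$(\arabic*)$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\AdS}{\mathrm{AdS}^{3}}
\newcommand{\SL}{\mathrm{SL}(2,\mathbb{R})}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb{R})}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\one}{\mathbf{1}}

\title{Counting orbits and discrete spectrum for arbitrary discontinuous groups for the anti-de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kannaka [Selecta Math.\ 2024] constructed non-sharp discontinuous groups for $\AdS$ whose orbit counting at a given point grows arbitrarily fast, and others for which the Laplacian of the quotient has infinitely many $L^2$-eigenvalues. We treat \emph{all} discontinuous groups $\Gamma$. The counting $N_\Gamma(x,R)$, divided by the volume of the pseudo-ball, always converges in $L^2(\Gamma\backslash\AdS)$, and $N_\Gamma(x,R)=o(e^R\log\log R)$ almost everywhere, although arbitrarily fast growth can occur on a dense set. The number $4m(m-1)$ is an $L^2$-eigenvalue of infinite multiplicity for every $\Gamma$ and every integer $m\geq44$, and $44$ is optimal. For a general semisimple symmetric space, we remove the sharpness assumption from the theorem of Kassel and Kobayashi on the infinitude of the discrete spectrum, and we prove that the Laplacian of every quotient is essentially self-adjoint.
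\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The counting for an arbitrary discontinuous group}

This paper concerns discontinuous groups $\Gamma$ for the $3$-dimensional anti-de Sitter space $\AdS$, with no assumption of sharpness or finite generation. We show that
\begin{itemize}
\item in mean square, a $\Gamma$-orbit grows no faster than the volume;
\item the Laplacian of $\Gamma\backslash\AdS$ always has infinitely many $L^2$-eigenvalues.
\end{itemize}

We first fix the terminology. Let $X=G/H$ be a semisimple symmetric space. A \emph{discontinuous group} for $X$ is a discrete subgroup $\Gamma\subset G$ whose action on $X$ is properly discontinuous and free. We put $X_\Gamma:=\Gamma\backslash X$ and
\[
N_\Gamma(x,R):=\#(\Gamma x\cap B(R)),
\]
where $B(R)$ is the pseudo-ball of radius $R$ (Section \ref{sec:prelim}). For $X=\AdS=\SL$ we take $G=\SL\times\SL$, and $\vol B(R)$ is a constant multiple of $\cosh R-1$.

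Kassel and Kobayashi \cite{KK16} introduced a quantitative form of properness, called \emph{sharpness}, and showed that it implies
\begin{equation}\label{eq:exp}
\exists A,a>0,\ \forall x\in X,\ \forall R>0,\quad N_\Gamma(x,R)\leq Ae^{aR}.
\end{equation}
Sharpness is automatic for finitely generated discontinuous groups for $\AdS$ (Kassel; see Gu\'eritaud--Kassel \cite{GK17}), and for cocompact ones in general (Kassel--Tholozan \cite{KT24}). Kannaka \cite[Thms.\ 1.1 and 1.2]{Kan24} studied a family of non-sharp groups for $\AdS$. Some of them satisfy \eqref{eq:exp}. On the other hand, given one point $x$ and an increasing function $f$, one of them satisfies $N_\Gamma(x,R)/f(R)\to\infty$. Thus no pointwise bound holds for all $\Gamma$. We prove that there is nevertheless a general law.

\begin{thm}\label{thm:count}
Let $\Gamma$ be any discontinuous group for $X=\AdS$.
\begin{enumerate}
\item The functions $N_\Gamma(\cdot,R)/\vol B(R)$ converge in $L^2(X_\Gamma)$ as $R\to\infty$. If $X_\Gamma$ has finite volume, the limit has integral $1$.
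\item For almost every $x\in X$, we have $N_\Gamma(x,R)=o(e^R\log\log R)$.
\end{enumerate}
\end{thm}

In the opposite direction, the fast growth found in \cite{Kan24} can be imposed at many points at once.

\begin{thm}\label{thm:fast}
Let $S\subset\AdS$ be countable and $f\colon\R\to\R_{>0}$ increasing. There is a discontinuous group $\Gamma$ for $\AdS$ such that
\[
\lim_{R\to\infty}\frac{N_\Gamma(x,R)}{f(R)}=\infty\quad\text{for all }x\in S.
\]
If $S$ is dense, then $\limsup_{R\to\infty}N_\Gamma(x,R)/f(R)=\infty$ for all $x$ in a dense $G_\delta$ set.
\end{thm}

\begin{rem}
Suppose $f(R)\geq e^{2R}$, and let $\Gamma$ be arbitrary. By Theorem \ref{thm:count}, the set where the upper limit is infinite is null. The set where the limit is infinite is also meagre, being covered by the closed null sets $\{x\mid N_\Gamma(x,R)\geq f(R)\text{ for all }R\geq n\}$. So Theorem \ref{thm:fast} cannot be improved in measure or in category.

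The factor $e^R$ in Theorem \ref{thm:count} $(2)$ cannot be lowered, as lattices in $\SL\times\{1\}$ show. We do not know whether the bound $O(e^R)$ holds almost everywhere for every $\Gamma$.
\end{rem}

Table \ref{tab} compares these statements.

\begin{table}[htb]
\centering
\caption{Growth of the counting for $\AdS$}\label{tab}
\begin{tabular}{|c|c|c|c|}
\hline
 & $\Gamma$ & $x$ & $N_\Gamma(x,R)$\\ \hline
\cite{KK16} & every sharp & all & $\leq Ae^{aR}$\\ \hline
\cite{Kan24} & some non-sharp & all & $\leq Ae^{aR}$\\ \hline
\cite{Kan24} & some non-sharp & one given point & $\gg f(R)$\\ \hline
Theorem \ref{thm:fast} & some & a given countable set & $\gg f(R)$\\ \hline
Theorem \ref{thm:count} (1) & every & in mean square & $O(e^R)$\\ \hline
Theorem \ref{thm:count} (2) & every & almost all & $o(e^R\log\log R)$\\ \hline
\end{tabular}
\end{table}

\subsection{Spectrum of the Laplacian on $\Gamma\backslash\AdS$}

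Let $\square$ be the Laplacian of $X_\Gamma$. An \emph{$L^2$-eigenvalue} is a number $t$ for which $\square\varphi=t\varphi$ has a nonzero weak solution in $L^2(X_\Gamma)$. The dimension of the space of solutions is its \emph{multiplicity}.

If a discontinuous group $\Gamma$ for $\AdS$ satisfies \eqref{eq:exp}, then $4m(m-1)$ is an $L^2$-eigenvalue for all integers $m$ beyond a bound depending on $\Gamma$ \cite{KK16}, and its multiplicity tends to infinity with $m$ \cite{Kan21}. Kannaka asked what happens for non-sharp groups, and treated examples which still satisfy \eqref{eq:exp} \cite[Thm.\ 1.5]{Kan24}. Infinite multiplicity is known for standard quotients; see \cite[Rem.\ 1.2]{Kan21} and Mehdi--Olbrich \cite{MO26}.

We answer the question for all $\Gamma$. By a theorem of Kassel (Fact \ref{fact:kassel}), one of the two projections of $\Gamma$ to $\PSL$ has finite kernel and discrete image $\Lambda$. Let $\area(\Gamma)\in(0,\infty]$ be the hyperbolic area of $\Lambda\backslash\mathbb{H}^2$.

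\begin{thm}\label{thm:spec}
Let $\Gamma$ be any discontinuous group for $\AdS$. If an integer $m\geq2$ satisfies $(m-1)\area(\Gamma)>2\pi$, then $4m(m-1)$ is an $L^2$-eigenvalue of infinite multiplicity on $\Gamma\backslash\AdS$. In particular, this holds
\begin{enumerate}
\item for all $m\geq44$, for every $\Gamma$;
\item for all $m\geq3$, if $\Gamma$ is torsion-free;
\item for all $m\geq2$, if $\Gamma$ is not finitely generated (e.g.\ if $\Gamma$ is non-sharp).
\end{enumerate}
None of the bounds $44$, $3$, $2$ can be lowered.
\end{thm}

\subsection{General semisimple symmetric spaces}

The estimate behind these results is not special to $\AdS$. We write $\varphi^\Gamma(x):=\sum_{\gamma\in\Gamma}\varphi(\gamma x)$ for the \emph{Poincar\'e series} of a function $\varphi$ on $X$. A \emph{joint eigenfunction} is a common eigenfunction of all $G$-invariant differential operators on $X$. The maximal compact subgroup $K$ is chosen as in Section \ref{sec:prelim}.

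\begin{thm}\label{thm:general}
Let $X=G/H$ be a noncompact semisimple symmetric space, with $G$ connected and linear, and let $\Gamma$ be any discontinuous group for $X$.
\begin{enumerate}
\item There is $C>0$ with $\|N_\Gamma(\cdot,R)\|_{L^2(X_\Gamma)}\leq C\vol B(R+1)$ for all $R>0$.
\item If $\varphi\in L^1(X)$ is a $K$-finite joint eigenfunction, then $\varphi^\Gamma$ converges absolutely almost everywhere and belongs to $L^2(X_\Gamma)$.
\item Suppose $\operatorname{rank}G/H=\operatorname{rank}K/(K\cap H)$. There is a sequence $t_n\to\infty$, depending only on $X$, such that the multiplicity of $t_n$ as an $L^2$-eigenvalue on $X_\Gamma$ tends to infinity. In particular, the discrete spectrum is infinite.
\item The Laplacian is essentially self-adjoint on $C_c^\infty(X_\Gamma)$.
\end{enumerate}
\end{thm}

For sharp $\Gamma$, the infinitude of the discrete spectrum is the main theorem of \cite{KK16}. The eigenfunctions that we construct for (3) are joint eigenfunctions. Without the rank condition these do not exist in $L^2$ even for trivial $\Gamma$ \cite{OM84}. We do not prove infinite multiplicity, or a threshold independent of $\Gamma$, in this generality.

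Assertion (4) answers \cite[Question 1.1 (c)]{KK19} for symmetric spaces, including uniqueness of the extension. It was known for certain classes of standard quotients \cite{KK19,MO26}. For compact quotients it was predicted by a conjecture of Colin de Verdi\`ere and Le Bihan; see \cite[Sect.\ 1.3]{MO26}.

The main idea is the following. Although $G$ does not act on $X_\Gamma$, Gelfand's commutativity theorem lets us move a $K$-bi-invariant average from one side of the inner product $\langle\varphi^\Gamma,\psi^\Gamma\rangle$ to the other. This turns an $L^2$-estimate into the product of a trivial $L^1$-estimate and a trivial $L^\infty$-estimate.

\subsection{Organization of the paper}

Section \ref{sec:prelim} recalls pseudo-balls and properness. Section \ref{sec:key} proves the key estimate and Theorem \ref{thm:general} (1), (2). Section \ref{sec:count} proves Theorems \ref{thm:count} and \ref{thm:fast}. Section \ref{sec:spec} proves Theorem \ref{thm:spec} and Theorem \ref{thm:general} (3), (4).

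\medskip
\noindent\textbf{Notation}. $\one_Z$ is the indicator function of $Z$. The letter $C$ denotes a positive constant which may change from line to line.

\section{Preliminary results}\label{sec:prelim}
\subsection{Pseudo-balls and Poincar\'e series}

Let $G$ be a connected linear semisimple Lie group, $\sigma$ an involution of $G$, and $H$ an open subgroup of $G^\sigma$. Put $X=G/H$ and $o=eH$. Fix a Cartan involution $\theta$ commuting with $\sigma$, put $K=G^\theta$, and write $\mathfrak g=\mathfrak k+\mathfrak p=\mathfrak h+\mathfrak q$ for the two eigenspace decompositions. The metrics on $X$ and $G/K$ come from positive multiples of the Killing form.

Let $|g|$ be the distance from $p_0:=eK$ to $gp_0$ in $G/K$, and $G_r:=\{g\mid |g|\leq r\}$. The set $G_r$ is compact, $K$-bi-invariant and symmetric. We put
\[
\|x\|:=\min\{|g|\mid go=x\},\qquad B(R):=\{x\in X\mid\|x\|\leq R\}.
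\]
Then $\|gx\|\leq|g|+\|x\|$, and $\vol B(R)$ grows at most exponentially. Let $A=\exp\mathfrak a$, with $\mathfrak a$ maximal abelian in $\mathfrak p\cap\mathfrak q$. One has $X=KAo$ and $\|kao\|=|a|$, so $\|\cdot\|$ is the pseudo-distance of \cite{KK16} up to scale.

\begin{fact}[Wavefront lemma, Eskin--McMullen {\cite[Thm.\ 3.1]{EM93}}]\label{fact:wave}
There is a neighborhood $U\subset B(1)$ of $o$ such that $gU\subset G_1go$ for all $g\in KA$.
\end{fact}

Let $\Gamma$ be a discontinuous group for $X$. For measurable $\varphi,\psi\geq0$, unfolding gives
\begin{equation}\label{eq:unfold}
\int_{X_\Gamma}\varphi^\Gamma=\int_X\varphi,\qquad
\langle\varphi^\Gamma,\psi^\Gamma\rangle_{X_\Gamma}=\sum_{\gamma\in\Gamma}\int_X\varphi(\gamma x)\psi(x)\,dx.
\end{equation}
Note that $N_\Gamma(\cdot,R)=\one_{B(R)}^\Gamma$. If $\varphi$ is bounded and supported in a compact set $Z$, then $\varphi^\Gamma$ is bounded, because the number of its nonzero terms at any point is at most $\#\{\gamma\mid\gamma Z\cap Z\neq\emptyset\}$. If $\varphi\in L^1(X)$, the series converges in $L^1_{\mathrm{loc}}(X)$. Hence $\varphi^\Gamma$ satisfies weakly every invariant differential equation satisfied by $\varphi$.

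\subsection{Discontinuous groups for $\AdS$}

The group $G=\SL\times\SL$ acts on $\AdS=\SL$ by $(\alpha,\beta)x=\alpha x\beta^{-1}$. The Lorentzian metric has curvature $-1$. We scale the metric of $G/K$ so that, as in \cite{Kan24},
\[
\|x\|=d(i,xi),\qquad 2\cosh\|x\|=\operatorname{Tr}({}^txx),
\]
where $d$ is the distance of the upper half-plane $\mathbb H^2$. For $\gamma=(\alpha,\beta)$ put $\delta(\gamma):=\|\alpha\|-\|\beta\|$.

\begin{fact}[Kobayashi \cite{Kob96}, Benoist \cite{Ben96}]\label{fact:proper}
A discrete subgroup $\Gamma\subset G$ acts properly discontinuously on $\AdS$ if and only if $\{\gamma\in\Gamma\mid|\delta(\gamma)|\leq c\}$ is finite for every $c>0$.
\end{fact}

\begin{fact}[Kassel {\cite[Thm.\ 1.2]{Kas08}}]\label{fact:kassel}
Let $\Gamma$ be a discontinuous group for $\AdS$. After exchanging the two factors if necessary, $\delta$ is bounded below on $\Gamma$. Consequently the first projection $\Gamma\to\PSL$ has finite kernel and discrete image.
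\end{fact}

The exchange of factors is induced by the isometry $x\mapsto x^{-1}$, so it does not affect our statements.

\section{Square integrability of Poincar\'e series}\label{sec:key}

In this section $X$ and $\Gamma$ are as in Theorem \ref{thm:general}. For a finite measure $\nu$ on $G$, put $(\nu*\varphi)(x):=\int_G\varphi(g^{-1}x)\,d\nu(g)$. Let $\check\nu$ be the image of $\nu$ under inversion. A function on $G$ is identified with a measure by means of Haar measure.

\subsection{A symmetry of the inner product}

\begin{lem}\label{lem:sym}
Let $\nu$ be a finite positive $K$-bi-invariant measure on $G$, and let $\varphi,\psi\geq0$ be $K$-invariant measurable functions on $X$. Then
\[
\langle(\nu*\varphi)^\Gamma,\psi^\Gamma\rangle_{X_\Gamma}=\langle\varphi^\Gamma,(\check\nu*\psi)^\Gamma\rangle_{X_\Gamma}.
\]
\end{lem}

\begin{proof}
Let $\mu_\gamma$ be the $K$-bi-invariant probability measure on $K\gamma^{-1}K$. For $K$-invariant $\varphi',\psi'\geq0$ we have
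\[
\int_X\varphi'(\gamma x)\psi'(x)\,dx=\langle\mu_\gamma*\varphi',\psi'\rangle_X.
\]
By Gelfand's theorem, $K$-bi-invariant finite measures on $G$ commute under convolution. Therefore
\[
\langle\mu_\gamma*\nu*\varphi,\psi\rangle_X=\langle\nu*\mu_\gamma*\varphi,\psi\rangle_X=\langle\mu_\gamma*\varphi,\check\nu*\psi\rangle_X.
\]
Sum over $\gamma\in\Gamma$ and use \eqref{eq:unfold}. All terms are nonnegative, so no convergence is required.
\end{proof}

\subsection{A key proposition}

\begin{prop}\label{prop:key}
For every bounded, compactly supported function $f$ on $G$, there is $C>0$ such that
\[
\big\|(|f|*|\varphi|)^\Gamma\big\|_{L^2(X_\Gamma)}\leq C\|\varphi\|_{L^1(X)}\quad\text{for all }\varphi\in L^1(X).
\]
\end{prop}

\begin{proof}
We may assume $f=\one_{G_r}$ and $\varphi\geq0$. Choose a Borel map $s\colon X\to KA$ with $s(y)o=y$. Let $\nu$ be the image of the measure $f_1(g)\varphi(y)\,dg\,dy\,dk$ on $G\times X\times K$ under $(g,y,k)\mapsto gs(y)k$, where $f_1=\one_{G_{r+1}}$ and $dk$ has mass $1$. Then $\nu$ is $K$-bi-invariant, and $\nu(G)=\vol(G_{r+1})\|\varphi\|_{L^1}$. With $U$ as in Fact \ref{fact:wave}, we claim that
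\begin{equation}\label{eq:dom}
\vol(U)\,f*\varphi\leq\nu*\one_{B(1)}\quad\text{almost everywhere}.
\end{equation}

Indeed, let $\omega\geq0$ be measurable on $X$. For $y\in X$ and $u\in U$, we have $y\in G_1s(y)u$. Since $G$ is unimodular,
\[
\int_{G_r}\omega(gy)\,dg\leq\int_{G_{r+1}}\omega(gs(y)u)\,dg.
\]
Integrate against $\varphi(y)\,dy\,du$ over $X\times U$, and on the right enlarge $U$ to the $K$-invariant set $B(1)$. This gives $\vol(U)\langle f*\varphi,\omega\rangle\leq\langle\nu*\one_{B(1)},\omega\rangle$, which proves \eqref{eq:dom}.

Now Lemma \ref{lem:sym} and \eqref{eq:unfold} yield
\[
\|(\nu*\one_{B(1)})^\Gamma\|_{L^2}^2
=\langle\one_{B(1)}^\Gamma,(\check\nu*\nu*\one_{B(1)})^\Gamma\rangle
\leq\|\one_{B(1)}^\Gamma\|_{L^\infty}\,\nu(G)^2\vol B(1).
\]
Together with \eqref{eq:dom}, this proves the proposition.
\end{proof}

\begin{cor}\label{cor:decay}
If $e^{-c\|x\|}$ is integrable on $X$ and $|\varphi(x)|\leq Ce^{-c\|x\|}$, then $|\varphi|^\Gamma\in L^2(X_\Gamma)$.
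\end{cor}

\begin{proof}
We have $e^{-c\|\cdot\|}\leq C\,\one_{G_1}*e^{-c\|\cdot\|}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general} (1) and (2)]
For (1), apply Proposition \ref{prop:key} to the inequality $\vol(G_1)\one_{B(R)}\leq\one_{G_1}*\one_{B(R+1)}$.

For (2), the lift of $\varphi$ to $G$ is $K$-finite and finite under the center of the enveloping algebra. By Harish-Chandra \cite[Thm.\ 1]{HC66}, $\varphi=f*\varphi$ for some $f\in C_c^\infty(G)$. So Proposition \ref{prop:key} applies again.
\end{proof}

\section{The counting for $\AdS$}\label{sec:count}
\subsection{Averaging operators}

Let $X=\AdS=\SL$. The $K$-invariant functions on $X$ are the \emph{radial} ones, that is, the functions of $\|x\|$. Let $\mathcal H\subset L^2(X_\Gamma)$ be the closure of the space of all $\varphi^\Gamma$ with $\varphi$ radial, bounded and compactly supported.

Let $\nu$ be a compactly supported $\mathrm{SO}(2)$-bi-invariant probability measure on $\SL$. Then $\check\nu=\nu$. Left convolution by $\nu$ on radial functions is the action of a $K$-bi-invariant measure on $G$, namely the product of $\nu$ and the Haar probability of $\mathrm{SO}(2)$. By Lemma \ref{lem:sym}, the operator
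\[
T_\nu\varphi^\Gamma:=(\nu*\varphi)^\Gamma
\]
is symmetric. It is well defined: if $\varphi^\Gamma=0$, then $(\nu*\varphi)^\Gamma\in\mathcal H$ is orthogonal to $\mathcal H$. Moreover,
\[
\|T_\nu^n\varphi^\Gamma\|^2=\langle\varphi^\Gamma,T_\nu^{2n}\varphi^\Gamma\rangle\leq\|\varphi^\Gamma\|_{L^\infty}\|\varphi\|_{L^1}.
\]
The sequence $\|T_\nu^n\varphi^\Gamma\|$ is thus bounded. It is log-convex by symmetry and the Cauchy--Schwarz inequality, hence nonincreasing. So $T_\nu$ extends to a self-adjoint contraction of $\mathcal H$.

By linearity and continuity, we obtain a $*$-representation on $\mathcal H$ of the commutative Banach algebra of radial $L^1$-functions. It is nondegenerate, since radial approximate identities converge strongly to the identity. The Hermitian characters of this algebra are given by the bounded real spherical functions $\Phi_\lambda$, $\lambda\geq0$ (see \cite[Ch.\ IV]{Hel84}). Here $\Phi_\lambda$ is the radial eigenfunction of the Laplacian of $\mathbb H^2$ with eigenvalue $-\lambda$ and $\Phi_\lambda(0)=1$. Consequently there is a projection-valued measure $E$ on $[0,\infty)$ such that
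\begin{equation}\label{eq:spectral}
T_\nu=\int\hat\nu(\lambda)\,dE(\lambda),\qquad\hat\nu(\lambda):=\int\Phi_\lambda(\|g\|)\,d\nu(g).
\end{equation}
We have $\Phi_0=1$ and $|\Phi_\lambda|\leq1$. The following bounds are standard.

\begin{lem}\label{lem:sph}
Put $\lambda':=\min(\lambda,1/4)$. Uniformly for $\lambda,t\geq0$,
\[
|\Phi_\lambda(t)|\leq Ce^{-\lambda't/2},\qquad|\Phi_\lambda(t+1)-\Phi_\lambda(t)|\leq C\lambda'e^{-\lambda't/2}.
\]
\end{lem}

\begin{proof}
Write $\lambda=u(1-u)$, with $u\in[0,1/2]$ if $\lambda\leq1/4$, and $\operatorname{Re}u=1/2$ otherwise. Then
\[
\Phi_\lambda(t)=\frac1\pi\int_0^\pi(\cosh t+\sinh t\cos\vartheta)^{-u}\,d\vartheta.
\]
For $\lambda\geq1/4$, we get $|\Phi_\lambda|\leq\Phi_{1/4}\leq Ce^{-t/4}$, which gives both bounds.

For $\lambda\leq1/4$, H\"older's inequality gives $\Phi_\lambda\leq\Phi_{1/4}^{2u}\leq Ce^{-\lambda t/2}$, since $u\geq\lambda$. The differential equation gives
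\[
|\Phi_\lambda'(t)|=\frac{\lambda}{\sinh t}\int_0^t\Phi_\lambda(r)\sinh r\,dr\leq C\lambda\int_0^te^{-\lambda r/2}e^{r-t}\,dr\leq C\lambda e^{-\lambda t/2}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:count}}

\begin{proof}[Proof of (1)]
Put $\chi_R:=\one_{B(R)}/\vol B(R)$ and $v_R:=\chi_R^\Gamma=N_\Gamma(\cdot,R)/\vol B(R)$. We regard $\chi_R$ also as a probability measure on $\SL$, and write $T_R$ for $T_{\chi_R}$. By Lemma \ref{lem:sph}, $\hat\chi_R(\lambda)\to0$ as $R\to\infty$ for every $\lambda>0$. Hence $T_R\to E(\{0\})$ strongly.

The vector $\kappa:=E(\{0\})v_\varepsilon$ does not depend on $\varepsilon>0$. To see this, apply $E(\{0\})$ to the identity $T_{\varepsilon'}v_\varepsilon=T_\varepsilon v_{\varepsilon'}$.

The triangle inequality gives $\one_{B(R-\varepsilon)}*\chi_\varepsilon\leq\one_{B(R)}\leq\one_{B(R+\varepsilon)}*\chi_\varepsilon$. Taking Poincar\'e series,
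\[
\frac{\vol B(R-\varepsilon)}{\vol B(R)}\,T_{R-\varepsilon}v_\varepsilon\leq v_R\leq\frac{\vol B(R+\varepsilon)}{\vol B(R)}\,T_{R+\varepsilon}v_\varepsilon.
\]
The two bounds tend in $L^2$ to $e^{-\varepsilon}\kappa$ and $e^\varepsilon\kappa$. Thus
\[
\limsup_{R\to\infty}\|v_R-\kappa\|\leq(e^\varepsilon-e^{-\varepsilon})\|\kappa\|
\]
for every $\varepsilon>0$, and $v_R\to\kappa$ in $L^2$. If $X_\Gamma$ has finite volume, the convergence also holds in $L^1$, and $\int v_R=1$ by \eqref{eq:unfold}.
\end{proof}

For (2) we use square functions and a reduction to spectral projections, as in the ergodic theorems of Stein \cite{Ste61} and Gaposhkin \cite{Gap81}.

\begin{proof}[Proof of (2)]
Let $\mu_n$ be the bi-invariant probability measure on $\{\|g\|=n\}$. Put $v:=\one_{B(2)}^\Gamma$ and $w_n:=T_{\mu_n}v$. If $n\leq\|x\|<n+1$, then a proportion at least $C^{-1}e^{-n}$ of the circle of radius $n$ about $i$ lies within distance $2$ of $xi$. That is, $(\mu_n*\one_{B(2)})(x)\geq C^{-1}e^{-n}$. Hence
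\[
N_\Gamma(x,R)\leq C\sum_{0\leq n\leq R}e^nw_n(x),
\]
and it suffices to show that $w_n=o(\log\log n)$ almost everywhere.

Lemma \ref{lem:sph} implies $|1-\Phi_\lambda(n)|\leq C\lambda'n$. Use this when $\lambda\leq2^{-k}$, and the first bound of the lemma otherwise. We obtain, uniformly in $\lambda$,
\[
\sum_{k\geq2}\big|\Phi_\lambda(2^k)-\one_{[0,2^{-k}]}(\lambda)\big|^2\leq C.
\]
The second bound of the lemma gives $\sum_nn|\Phi_\lambda(n+1)-\Phi_\lambda(n)|^2\leq C$. Put $E_k:=E([0,2^{-k}])$. By \eqref{eq:spectral}, the two series
\[
\sum_{k\geq2}|w_{2^k}-E_kv|^2,\qquad\sum_nn|w_{n+1}-w_n|^2
\]
are integrable on $X_\Gamma$, hence converge almost everywhere. For $2^k\leq n<2^{k+1}$, the Cauchy--Schwarz inequality gives
\[
|w_n-w_{2^k}|^2\leq\sum_{l\geq2^k}l\,|w_{l+1}-w_l|^2.
\]
Therefore $w_n-E_kv\to0$ almost everywhere, where $k=\lfloor\log_2n\rfloor$.

The functions $y_k:=E_kv-E_{k+1}v$ are orthogonal, and $\sum\|y_k\|^2<\infty$. By the Rademacher--Menshov theorem, $\sum_{k\geq2}y_k/\log k$ converges almost everywhere. Kronecker's lemma then gives $E_kv=o(\log k)$ almost everywhere, as required.
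\end{proof}

\subsection{Construction of $\Gamma$ with large counting}

Like the groups of \cite[Sect.\ 10.1]{GK17} and \cite{Kan24}, ours is an infinitely generated Schottky-type group. The difference is that we count powers of generators, whose two components have almost the same translation length. Put
\[
h(t):=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad u(s):=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
\]

\begin{proof}[Proof of Theorem \ref{thm:fast}]
We may assume $S\neq\emptyset$. List $S$ as $x_1,x_2,\ldots$, each point occurring infinitely often. Choose $r_k\in\mathrm{SO}(2)$ and $M_k>1$ so that the half-planes $P_k:=r_k\{z\in\mathbb H^2\mid|z|>M_k\}$ have the following property: seen from $i$, the angle between $P_k$ and $\bigcup_{l\neq k}P_l$ is bounded below by some $\vartheta_k>0$. The law of cosines gives constants $c_k>0$ with
\begin{equation}\label{eq:angle}
d(z,z')\geq d(i,z)+d(i,z')-c_k\qquad(z\in P_k,\ z'\in P_l,\ l\neq k).
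\end{equation}
Choose $s_k>4M_k$ with $2\log s_k\geq2+2\|x_k\|+c_k+k$, and put $R_k:=\|u(s_k)\|+\|x_k\|+1$. Then $R_k\to\infty$. Let $k'$ be the first index after $k$ with $x_{k'}=x_k$, and choose $\varepsilon_k\in(0,1)$ with $1/\varepsilon_k\geq(R_{k'}+1)f(R_{k'}+1)$. Let $\Gamma$ be generated by the elements $\gamma_k=(\alpha_k,\beta_k)$, where
\[
\alpha_k:=r_ku(s_k)h(1)u(-s_k)r_k^{-1},\qquad\beta_k:=x_k^{-1}r_kh(1-\varepsilon_k)r_k^{-1}x_k.
\]

We first check that $\Gamma$ is discontinuous. Let $n\neq0$. The conjugate $r_k^{-1}\alpha_k^nr_k$ is the map $z\mapsto s_k+e^n(z-s_k)$. If $|z|\leq M_k$, the image has modulus at least $s_k/2-M_k>M_k$. So $\alpha_k^n$ maps the complement of $P_k$ into $P_k$. The upper right entry of this conjugate is $-2s_k\sinh(n/2)$, which gives $\|\alpha_k^n\|\geq|n|+2\log s_k-2$. Also $\|\beta_k^n\|\leq|n|(1-\varepsilon_k)+2\|x_k\|$. Hence
\[
\delta(\gamma_k^n)\geq c_k+k+\varepsilon_k|n|.
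\]

Let $\gamma=(\alpha,\beta)=\gamma_{k_1}^{n_1}\cdots\gamma_{k_l}^{n_l}$, with all $n_j\neq0$ and $k_j\neq k_{j+1}$. By ping-pong, $\alpha i\in P_{k_1}$. Induction on $l$, using \eqref{eq:angle} with $z=\alpha_{k_1}^{-n_1}i$, gives $\|\alpha\|\geq\sum_j(\|\alpha_{k_j}^{n_j}\|-c_{k_j})$. Since $\|\beta\|\leq\sum_j\|\beta_{k_j}^{n_j}\|$, we obtain
\[
\delta(\gamma)\geq\sum_{j=1}^l(k_j+\varepsilon_{k_j}|n_j|).
\]
Thus $\Gamma$ is free on the $\gamma_k$, and $|\delta|$ has finite sublevel sets on $\Gamma$. So $\Gamma$ is discrete, and acts properly discontinuously by Fact \ref{fact:proper}. It acts freely because it is torsion-free.

Next we count. For $n\geq0$,
\[
\gamma_k^{-n}x_k=r_k\,u\big(s_k(1-e^{-n})\big)\,h(-n\varepsilon_k)\,r_k^{-1}x_k.
\]
This point lies in $B(R_k)$ if $n\leq1/\varepsilon_k$. So $N_\Gamma(x_k,R_k)\geq1/\varepsilon_k$. Given $x\in S$ and a large $R$, take the largest $k$ with $x_k=x$ and $R_k\leq R$. Then $R<R_{k'}$, and
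\[
N_\Gamma(x,R)\geq1/\varepsilon_k\geq(R+1)f(R+1).
\]
This proves the first assertion.

For $y$ near $x$ we have $N_\Gamma(y,R+1)\geq N_\Gamma(x,R)$. So for every $n$, the interior of $\{y\mid N_\Gamma(y,R)\geq Rf(R)\text{ for some }R\geq n\}$ contains $S$. The second assertion follows by intersecting these open sets.
\end{proof}

\section{Application to the spectral analysis}\label{sec:spec}
\subsection{Relations among reproducing kernels}

Identify $\mathbb H^2$ with the unit disk $\D$, so that $i$ corresponds to $0$. Let $m\geq2$. The discrete series representation $\pi_m$ of $\SL$ of weight $2m$ acts on the holomorphic functions on $\D$ that are square integrable for the weight $(1-|z|^2)^{2m-2}$. We have $\pi_m(-1)=1$. With the norm scaled so that $\|1\|=1$, the functions
\[
e_b(z):=(1-|b|^2)^m(1-\bar bz)^{-2m}\qquad(b\in\D)
\]
are unit vectors with dense span, and $\langle F,e_z\rangle=(1-|z|^2)^mF(z)$. The vector $\pi_m(g)e_b$ is a unimodular multiple of $e_{gb}$, and
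\begin{equation}\label{eq:kernel}
|\langle e_b,e_z\rangle|=\cosh^{-2m}\big(d(b,z)/2\big).
\end{equation}

The next lemma belongs to the family of density theorems for Bergman spaces; compare Seip \cite{Sei93} and Jones \cite{Jon20}. We give a direct proof, which covers infinite area.

\begin{lem}\label{lem:relation}
Let $\Lambda\subset\PSL$ be discrete, with $(m-1)\area(\Lambda\backslash\D)>2\pi$, and let $z_0\in\D$ have trivial stabilizer. If $(c_b)_{b\in\Lambda z_0}$ is bounded and $\sum_bc_be_b(z)=0$ for all $z\in\D$, then all $c_b$ vanish.
\end{lem}

\begin{proof}
The orbit $\Lambda z_0$ is uniformly separated and $m>1$. So $\sum_b\cosh^{-2m}(d(b,z)/2)$ is bounded on $\D$, and in particular $\sum_b(1-|b|^2)^m<\infty$. Hence
\[
F(z):=\sum_b\frac{\overline{c_b}\,(1-|b|^2)^m}{z-b}\left(\frac{1-|z|^2}{1-b\bar z}\right)^{2m-1}
\]
converges locally uniformly, with its derivatives, off the orbit. Since
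\[
\frac{\partial}{\partial\bar z}\,\frac{1-|z|^2}{1-b\bar z}=\frac{b-z}{(1-b\bar z)^2},
\]
we find
\[
\frac{\partial F}{\partial\bar z}=-(2m-1)(1-|z|^2)^{2m-2}\,\overline{\sum_bc_be_b(z)}=0.
\]
So $F$ is meromorphic. Its poles are simple and lie in the orbit, and its residue at $b$ is $\overline{c_b}(1-|b|^2)^m$. Assume that $F\not\equiv0$.

For $t>0$ put $L_t:=2\log\cosh(t/2)$ and
\[
n_t(z):=\sum_b\log^+\frac{\tanh(t/2)}{\tanh(d(b,z)/2)}.
\]
Let $M_t$ denote the average over hyperbolic circles of radius $t$. The functions $n_t$ and $M_tn_1$ are $\Lambda$-invariant. Unfolding and integrating in polar coordinates,
\begin{equation}\label{eq:mass}
\int_{\Lambda\backslash\D}n_t=2\pi L_t,\qquad\int_{\Lambda\backslash\D}M_tn_1=2\pi L_1.
\end{equation}

Put $V(z):=|F(z)|(1-|z|^2)^{1-m}$. Taking absolute values in the series gives
\[
V(z)\leq C\sum_b\cosh^{-2m}\big(d(b,z)/2\big)\coth\big(d(b,z)/2\big),
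\]
and therefore $\log V\leq C+n_1$. Jensen's formula gives, if $z$ is neither a zero of $F$ nor in the orbit,
\[
M_t(\log V)(z)\geq\log V(z)+(m-1)L_t-n_t(z).
\]
For $z=0$ this is the usual formula. The general case follows because, for an automorphism $g$ of $\D$, the function $V\circ g$ has the same form as $V$, with $F$ replaced by $(F\circ g)(g')^{1-m}$.

Combining the last two estimates, for almost every $z$,
\[
\liminf_{t\to\infty}\frac{n_t(z)+M_tn_1(z)}{L_t}\geq m-1.
\]
By Fatou's lemma and \eqref{eq:mass}, $(m-1)\area(\Lambda\backslash\D)\leq2\pi$. This is a contradiction. Hence $F\equiv0$, and all its residues vanish.
\end{proof}

\subsection{Proof of Theorem \ref{thm:spec}}

\begin{proof}
We may assume that the first projection $\Gamma\to\PSL$ has finite kernel $\Gamma_0$ and discrete image $\Lambda$, with $(m-1)\area(\Lambda\backslash\D)>2\pi$. Fix $z_0$ as in Lemma \ref{lem:relation}, and write $\pi_m(g)w$ as $gw$.

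Let $W$ be the space of finite linear combinations of the $e_b$ that are fixed by $\beta$ for all $(\alpha,\beta)\in\Gamma_0$. These $\beta$ form a finite group, which is conjugate to a group of rotations. Its fixed space in $\pi_m$ is thus infinite-dimensional. By averaging, $W$ is dense in that space, so $\dim W=\infty$.

For $w\in W$ and $z\in\D$, put $\varphi_{w,z}(x):=\langle xw,e_z\rangle$. As a matrix coefficient of $\pi_m$, this is an eigenfunction of $\square$ with eigenvalue $4m(m-1)$; see \cite[Ch.\ 9]{KK16}. By \eqref{eq:kernel}, $|\varphi_{w,z}(x)|\leq Ce^{-m\|x\|}$, and this bound is integrable because $m>1$. By Corollary \ref{cor:decay}, $|\varphi_{w,z}|^\Gamma\in L^2(X_\Gamma)$. It remains to show that the linear map $w\mapsto\varphi_{w,z_0}^\Gamma$ is injective.

Suppose $\varphi_{w,z_0}^\Gamma=0$. For every $z\in\D$,
\[
0=\langle\varphi_{w,z_0}^\Gamma,\varphi_{w,z}^\Gamma\rangle=\sum_{(\alpha,\beta)\in\Gamma}\int_X\langle x\beta^{-1}w,\alpha^{-1}e_{z_0}\rangle\,\overline{\langle xw,e_z\rangle}\,dx.
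\]
The unfolding is justified because the Poincar\'e series of the absolute values are in $L^2$. By the Schur orthogonality relations and complex conjugation,
\[
\sum_{(\alpha,\beta)\in\Gamma}\langle w,\beta^{-1}w\rangle\,\langle\alpha^{-1}e_{z_0},e_z\rangle=0.
\]
Group the terms according to $b=\alpha^{-1}z_0$. We obtain a relation $\sum_bc_be_b(z)=0$, with $|c_b|\leq\#\Gamma_0\,\|w\|^2$ and $c_{z_0}=\#\Gamma_0\,\|w\|^2$. Lemma \ref{lem:relation} gives $w=0$. This proves the main assertion.

Every Fuchsian group has covolume at least $\pi/21$, and one of finite covolume is finitely generated (Siegel \cite{Sie45}). A torsion-free one has covolume at least $2\pi$, by the Gauss--Bonnet formula. As $\Gamma_0$ is finite, $\Lambda$ is torsion-free if $\Gamma$ is, and $\Gamma$ is finitely generated if $\Lambda$ is. Assertions (1)--(3) follow.

For optimality, take $\Gamma=\Lambda'\times\{1\}$ with $\Lambda'\subset\SL$ discrete. This is a discontinuous group, and $\square$ is the Casimir operator of the right regular representation on $L^2(\Lambda'\backslash\SL)$. By Bargmann's classification, the only irreducible unitary representations with eigenvalue $4m(m-1)$ are $\pi_m$, its conjugate, and, for $m=1$, the trivial representation. The first two occur exactly when $\Lambda'$ has a nonzero square-integrable holomorphic automorphic form of weight $2m$. The last occurs only in finite volume. Consider the following groups.
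\begin{enumerate}
\item Let $\Lambda'$ be the preimage of the $(2,3,7)$ triangle group, and $m=43$. By Riemann--Roch, the space of forms of weight $86$ has dimension
\[
-85+\lfloor43/2\rfloor+\lfloor86/3\rfloor+\lfloor258/7\rfloor=0.
\]
\item Let $\Lambda'$ be the free group generated by $u(2)$ and its transpose, and $m=2$. The quotient is the thrice-punctured sphere, which has no cusp form of weight $4$.
\item Let $\Lambda'$ be the preimage of a group uniformizing $\mathbb C\smallsetminus\mathbb Z$, and $m=1$. It is not finitely generated and has infinite covolume. A square-integrable holomorphic $1$-form on $\mathbb C\smallsetminus\mathbb Z$ extends to $\mathbb C$, and so vanishes.
\end{enumerate}
In each case $4m(m-1)$ is not an $L^2$-eigenvalue.
\end{proof}

\subsection{Nonvanishing for general symmetric spaces}

We prove Theorem \ref{thm:general} (3). As in \cite{KK16,Kan21}, we make one term of the Poincar\'e series dominate the others. Our series need not be continuous, so this has to be done on a set of positive measure.

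We begin with a reduction. Let $G'$ be the product of the noncompact simple factors of $\mathrm{Ad}(G)$ on which $\sigma$ is not the identity. Let $H'$ and $\Gamma'$ be the images of $H$ and $\Gamma$ in $G'$. The symmetric space $X'=G'/H'$ is noncompact and satisfies the rank condition. Since $\mathfrak p\cap\mathfrak q\subset\mathfrak g'$, the projection $X\to X'$ preserves the pseudo-distance, and so it is proper. Hence $\Gamma\to\Gamma'$ has finite kernel, and $\Gamma'$ acts properly discontinuously on $X'$.

Functions on $X'$ are the functions on $X$ invariant under the kernel of $G\to G'$. Thus joint eigenfunctions pull back to joint eigenfunctions, with the same Laplace eigenvalue. Poincar\'e series pull back to Poincar\'e series, up to a constant factor. Square integrability on $X_\Gamma$ will follow from Corollary \ref{cor:decay} applied on $X$. Linear independence can be checked on $X'$, and our argument for it does not use freeness.

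So for the rest of this subsection we assume that \emph{$G$ is adjoint without compact factors, and $\mathfrak h$ contains no nonzero ideal of $\mathfrak g$}.

\begin{fact}[Flensted-Jensen \cite{FJ80}, Kassel--Kobayashi {\cite[Prop.\ 7.1]{KK16}}]\label{fact:FJ}
Under the rank condition, there are $q>0$, sequences $d_n\to\infty$ and $t_n\to\infty$, and real analytic joint eigenfunctions $\psi_n$ on $X$ such that
\[
\square\psi_n=t_n\psi_n,\qquad\psi_n(o)=1,\qquad|\psi_n(x)|\leq(\cosh q\|x\|)^{-d_n}.
\]
\end{fact}

These are the Flensted-Jensen functions along a sequence of parameters that moves away from the walls of the Weyl chamber.

\begin{lem}\label{lem:generic}
For almost every $g\in G$, we have $\|go\|>0$. If $\gamma\in G$ and $\gamma\neq e$, then also $\|g^{-1}\gamma go\|>0$ for almost every $g$.
\end{lem}

\begin{proof}
Let $Y:=Hp_0=\exp(\mathfrak p\cap\mathfrak h)p_0$ be the fixed set of $\sigma$ in $G/K$. It is a proper real analytic subset, since $X$ is noncompact. We have $\|go\|=0$ if and only if $g^{-1}p_0\in Y$. This proves the first assertion.

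If the second fails, then $g^{-1}\gamma^{-1}gp_0\in Y$ for all $g$, by analyticity. Replacing $g$ by $gk$ with $k\in K$, we find that this point lies in
\[
\bigcap_{k\in K}kY=\exp(\mathfrak p_1)p_0,\qquad\mathfrak p_1:=\bigcap_{k\in K}\mathrm{Ad}(k)(\mathfrak p\cap\mathfrak h).
\]
As $\mathfrak p_1$ is a $K$-invariant subspace of $\mathfrak p$, the sum $\mathfrak p_1+[\mathfrak p_1,\mathfrak p_1]$ is an ideal of $\mathfrak g$. It is contained in $\mathfrak h$, so $\mathfrak p_1=0$. Thus $\gamma$ acts trivially on $G/K$, and $\gamma=e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general} (3)]
Fix an integer $r\geq1$. By Lemma \ref{lem:generic}, there are $g_1,\ldots,g_r\in G$ such that $\|g_i^{-1}\gamma g_jo\|>0$ for all $\gamma\in\Gamma$ and all $i,j$ with $(i,\gamma)\neq(j,e)$. By proper discontinuity, there are relatively compact open neighborhoods $W_i$ of $g_i$ and constants $\varepsilon,c>0$ with the following property. If $g\in W_i$, $x\in W_jo$ and $(i,\gamma)\neq(j,e)$, then
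\[
\|g^{-1}\gamma x\|\geq\varrho(\gamma x),\qquad\text{where }\varrho(y):=\max(\varepsilon,\|y\|-c).
\]

Put $F_n:=(\cosh q\varrho)^{-d_n}$. The volume growth is at most exponential, so $F_n\to0$ in $L^1(X)$ by dominated convergence. Hence $F_n^\Gamma\to0$ in $L^1_{\mathrm{loc}}(X)$. For all large $n$, each set
\[
Z_j:=\{x\in W_jo\mid F_n^\Gamma(x)<1/(4r)\}
\]
therefore has positive measure.

Fix such an $n$. Choose $g_j'\in W_j$ so that every neighborhood of $g_j'o$ meets $Z_j$ in positive measure, and put $\varphi_j(x):=\psi_n(g_j'^{-1}x)$. By Fact \ref{fact:FJ}, on a subset of $Z_j$ of positive measure we have
\[
|\varphi_j(x)|>\frac12,\qquad\sum_{(i,\gamma)\neq(j,e)}|\varphi_i(\gamma x)|\leq rF_n^\Gamma(x)<\frac14.
\]
Given a nonzero vector $(a_1,\ldots,a_r)$, choose $j$ with $|a_j|$ maximal. Then $|\sum_ia_i\varphi_i^\Gamma|\geq|a_j|/4$ on that subset. So $\varphi_1^\Gamma,\ldots,\varphi_r^\Gamma$ are linearly independent. For large $n$ they are square integrable, by Corollary \ref{cor:decay}. Thus $t_n$ has multiplicity at least $r$ for all large $n$.
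\end{proof}

\subsection{Essential self-adjointness}

We return to general $X$ and $\Gamma$. The proof combines the wave equation method of Chernoff \cite{Che73} with the $L^1$--$L^\infty$ argument of Section \ref{sec:key}.

\begin{proof}[Proof of Theorem \ref{thm:general} (4)]
Up to a constant factor, $\square$ is induced by the Casimir element $\Omega$ of $\mathfrak g$. Define
\[
P\colon C_c^\infty(G)\to C_c^\infty(X_\Gamma),\qquad PF(\Gamma gH):=\sum_{\gamma\in\Gamma}\int_HF(\gamma gh)\,dh.
\]
This map is surjective, intertwines $\Omega$ and $\square$, and satisfies $\|PF\|_{L^1}\leq\|F\|_{L^1}$ for suitably normalized Haar measures.

Give $G$ the right-invariant Riemannian metric defined by the Killing form and $\theta$. It is complete, is invariant under left translation by $K$, and has at most exponential volume growth. Let $L$ be its Laplacian. For an irreducible representation $\tau$ of $K$, let $\mathcal C_\tau\subset C_c^\infty(G)$ be the $\tau$-isotypic subspace for left translation. The difference $\Omega-L$ is a multiple of the Casimir element of $\mathfrak k$. So $\Omega=L+c_\tau$ on $\mathcal C_\tau$, for a constant $c_\tau\geq0$.

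For $F\in\mathcal C_\tau$, let $F_t$ solve $\partial_t^2F_t=(L+c_\tau)F_t$, with $F_0=F$ and $\partial_tF_t|_{t=0}=0$. By finite propagation speed, $F_t$ lies in $\mathcal C_\tau$ and is supported within distance $|t|$ of the support of $F$. Also $\|F_t\|_{L^2}\leq e^{\sqrt{c_\tau}|t|}\|F\|_{L^2}$. Hence $\|F_t\|_{L^1}\leq C_Fe^{a|t|}$, where $a$ depends only on $\tau$ and $G$.

The functions $U_t:=PF_t\in C_c^\infty(X_\Gamma)$ satisfy $\partial_t^2U_t=\square U_t$. Since $\square$ is symmetric, $k(s,t):=\langle U_s,U_t\rangle$ satisfies $\partial_s^2k=\partial_t^2k$ and $\partial_tk(s,0)=0$. D'Alembert's formula gives
\[
2\|U_t\|_{L^2}^2=\langle U_{2t},U_0\rangle+\|U_0\|_{L^2}^2\leq\|U_0\|_{L^\infty}\|F_{2t}\|_{L^1}+\|U_0\|_{L^2}^2\leq Ce^{2a|t|}.
\]

Put $\mathcal D_\tau:=P\mathcal C_\tau$, and let $\mathcal H_\tau$ be its closure in $L^2(X_\Gamma)$. Let $z=\pm iy$, with $y>0$ so large that $\operatorname{Re}\sqrt z>a$. Suppose that $\phi\in\mathcal H_\tau$ is orthogonal to $(\square-z)\mathcal D_\tau$. Then $\partial_t^2\langle U_t,\phi\rangle=z\langle U_t,\phi\rangle$, so
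\[
\langle U_t,\phi\rangle=\langle U_0,\phi\rangle\cosh(t\sqrt z).
\]
The growth bound forces $\langle U_0,\phi\rangle=0$. As $F\in\mathcal C_\tau$ was arbitrary, $\phi=0$.

Thus the symmetric operator $\square|_{\mathcal D_\tau}$ in $\mathcal H_\tau$ has both deficiency indices zero. In particular, $(\square\pm i)\mathcal D_\tau$ is dense in $\mathcal H_\tau$. The spaces $\mathcal D_\tau$ span a dense subspace of $L^2(X_\Gamma)$, because the left $K$-finite functions are dense in $C_c^\infty(G)$. Therefore $(\square\pm i)C_c^\infty(X_\Gamma)$ is dense in $L^2(X_\Gamma)$, and $\square$ is essentially self-adjoint.
\end{proof}

\end{document}
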